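# The self-similar bound on the blow-up rate fails for the supercritical semilinear wave equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the focusing semilinear wave equation in three space dimensions, with any power $p>5$. For each $k\ge2$, we construct smooth compactly supported data whose solution first blows up at a single non-characteristic point, with an $H^1$ norm in similarity variables that grows at least like $|\log(T-t)|^{(k-1)/2}$. The Merle–Zaag estimate on the blow-up rate is therefore false for every energy supercritical power in this dimension. Near the singularity, the solution is a sum of $k$ self-similar solutions whose relative speeds tend to the speed of light.

## 1. Introduction

### 1.1 Motivation of the problem

We are interested in the blow-up rate for
$$\partial_t^2u=\Delta u+|u|^{p-1}u,\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1),\qquad x\in\mathbb R^N. \tag{1.1}$$
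Set $m=\frac2{p-1}$, and let $p_c=1+\frac4{N-1}$ and $p_S=1+\frac4{N-2}$ be the conformal and Sobolev exponents. The associated ODE blows up like $(T-t)^{-m}$.

A blow-up solution is defined below a 1-Lipschitz graph $t=T(x)$ (see [1]). A point $x_0$ is *non-characteristic* if $u$ is defined near the vertex of a cone $\{t<T(x_0)-\delta_0|x-x_0|\}$ with $\delta_0<1$. The similarity variables at $x_0$ are
$$y=\frac{x-x_0}{T(x_0)-t},\qquad s=-\log (T(x_0)-t),\qquad w(y,s)=(T(x_0)-t)^m u(t,x). \tag{1.2}$$
For $1<p\le p_c$, Merle and Zaag [15, 16, 17] proved that the ODE rate holds in the energy norm at every non-characteristic point. With $B$ the unit ball, their estimate reads
$$\limsup_{s\to\infty}\big(\|w(s)\|_{H^1(B)}+\|\partial_sw(s)\|_{L^2(B)}\big)<\infty. \tag{1.3}$$

Their Lyapunov functional is lost above $p_c$. For $p_c<p<p_S$, Killip, Stovall and Vişan [11] showed that $\int_s^{s+1}\|\nabla w\|^2_{L^2(B)}\le Ce^{(N-1-2m)s}$. Hamza and Zaag improved this by a factor $o(1)$ in [7], and by any negative power of $s$ in [8], where they also state the expectation that $w$ is bounded in this range. Kaabi [10] obtained the ODE rate under a hypothesis of approximation by explicit self-similar solutions.

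How far can (1.3) extend? The parabolic theory suggests no restriction on $p$. For the semilinear heat equation, the functional of Giga and Kohn [6] bounds the time averages of the weighted $H^1$ norm of $w$ for every $p>1$, even when the $L^\infty$ norm exceeds the ODE rate. The type II solutions of (1.1) due to Krieger, Schlag and Tataru [13] and to Collot [3] point the same way. They concentrate a stationary solution at a scale $\lambda\ll T-t$. Such a core contributes an amount of order $(\lambda/(T-t))^{N-2-2m}$ to $\|\nabla w\|_{L^2}^2$, which is bounded when $p\ge p_S$.

We show that (1.3) is nevertheless false when $N=3$, for every $p>p_S=5$. Denote the Lorentz boosts of a function $S$ by
$$S^\eta(t,x)=S(t\cosh\eta-x_1\sinh\eta,\ x_1\cosh\eta-t\sinh\eta,\ x_2,\ x_3).$$

**THEOREM 1 (Blow-up beyond the self-similar rate).** *Let $N=3$ and $p>5$. There is a positive radial solution $S$ of (1.1) in $\{t<|x|\}$, homogeneous of degree $-m$, with the following property. For every integer $k\ge2$, there exist $T>0$ and $u_0,u_1\in C_c^\infty(\mathbb R^3)$ whose solution $u$ satisfies:*

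*(i) $u$ is of class $C^2$ in $\{0\le t<\min(2T,\,T+|x|)\}$, and $T(0)=T$. In particular, $T$ is the first blow-up time, and the origin is the only blow-up point at that time and is non-characteristic.*

*(ii) In the variables (1.2) at $x_0=0$, uniformly for $|y|\le2$,*
$$w(y,s)=\Big(1+O\Big(\frac{\log s}s\Big)\Big)\sum_{j=1}^kS^{\eta_j(s)}(-1,y),\qquad \eta_j(s)=\frac{p-1}2\Big(j-\frac{k+1}2\Big)\log s+O(1).$$

*(iii) For some $c>0$ and all $t$ close to $T$,*
$$(T-t)^{m+1}\,\frac{\|\nabla u(t)\|_{L^2(B(0,T-t))}}{(T-t)^{3/2}}\ \ge\ c\,|\log(T-t)|^{\frac{k-1}2},$$
$$c\ \le\ \frac{(T-t)^m\|u(t)\|_{L^\infty(\mathbb R^3)}}{|\log(T-t)|^{\frac{k-1}2}}\ \le\ \frac1c .$$

The first quantity in (iii) is $\|\nabla w(s)\|_{L^2(B)}$. Taking $k>2q+1$, we get:

**COROLLARY 2.** *Let $N=3$, $p>5$ and $q>0$. There are $C_c^\infty$ data and a non-characteristic blow-up point at which $s^{-q}\|w(s)\|_{H^1(B)}\to\infty$. Thus (1.3) fails, even after averaging in time, and even if a fixed power of $|\log(T-t)|$ is allowed on its right-hand side.*

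*Remark 1.1.* The closest earlier results are one-dimensional. Merle and Zaag [18] showed that $w$ splits at a characteristic point into boosted ODE solutions, with the same law for $\eta_j$, and Côte and Zaag [4] constructed such solutions for every $k$. We take from them the multi-soliton ansatz and the Toda system. Their solitons alternate in sign and blow up on hyperplanes that become null, so the point is characteristic. Ours have the same sign and remain bounded away from the vertex, up to the forward light cone. This is why the phenomenon now occurs at a first, non-characteristic singularity. A logarithmic gain caused by interacting bubbles also appears in the work of Martel and Raphaël [14] on the Schrödinger equation.

*Remark 1.2.* The hypothesis $p>5$, that is $m<\frac12$, gives the existence of $S$. It also ensures that the radiation produced by the interaction, which decays like $|(t,x)|^{m-1}$, is smaller than $S$ at large distances. We make no claim about (1.3) for $p_c<p\le p_S$, and we do not know whether the excess in the energy norm can be a power of $T-t$.

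### 1.2 Strategy of the proof

We solve the integral form of (1.1) in weighted $L^\infty$ spaces, in the spirit of John [9]. The fundamental solution is positive and Lorentz invariant, so each soliton can be treated in its own rest frame with no loss from the boost. The proof has three parts:

- We find a self-similar solution $S$ that extends up to the forward light cone, and whose only axisymmetric neutral mode is the boost.
- We invert the linearized operator at $S$ modulo this mode, and identify the solvability condition.
- We cut space-time into shells adapted to each soliton and freeze the rapidity on each shell. The solvability conditions then form a discrete Toda system.

**Notation.** We move the blow-up point to the origin of $\mathbb R^{1+3}$. We write $X=(t,x)$, $r=|x|$, $\vartheta=x_1/r$ and $X_\pm=(t\pm x_1)/\sqrt2$, and $|X|$ is the Euclidean norm. The boost $\Lambda_\eta$ multiplies $X_\pm$ by $e^{\pm\eta}$, so that $g^\eta=g\circ\Lambda_{-\eta}$. Let
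$$\Omega=\{t\le r\}\setminus\{0\},\qquad \Gamma=\{t<-r\},\qquad \mathcal GF(t,x)=\frac1{4\pi}\int_{\mathbb R^3}\frac{F(t-|z|,x-z)}{|z|}\,dz .$$
The operator $\mathcal G$ inverts $\Box=\partial_t^2-\Delta$ and commutes with boosts. The values of $\mathcal GF$ in $\Omega$, or in $\Gamma$, depend only on those of $F$ in the same set.

All functions are invariant under rotations about the $x_1$-axis. We let $\mathcal B_\beta$ be the space of Borel functions on $\Omega$ with $\sup|X|^\beta|g|<\infty$. For a small $\varepsilon\in(0,\min(m,1-2m))$, we put $\mathcal B=\mathcal B_{m+\varepsilon}\cap\mathcal B_{m-\varepsilon}$. Finally,
$$V=pS^{p-1},\qquad \mathcal Tg=\mathcal G(Vg),\qquad \dot S=\partial_\eta S^\eta|_{\eta=0},$$
and $a\asymp b$ means $b/C\le a\le Cb$.

Sections 2, 3 and 4 carry out the three parts above. Section 5 contains three elementary lemmas on $\mathcal G$ that are used throughout.

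## 2. A self-similar solution defined up to the forward light cone

This section has two subsections. The first constructs a sequence of self-similar solutions close to the singular stationary solution $Lr^{-m}$, where $L^{p-1}=m(1-m)$. The second determines their neutral modes.

### 2.1 Construction

Self-similar solutions of this kind were found by Bizoń, Maison and Wasserman [2]; see also [5, 12]. We give a proof because we need uniform bounds and the continuation to $\Omega$. In this section, $y=r/|t|$ is a scalar and $D=y\partial_y$.

**PROPOSITION 2.1.** *For a sequence of values $\delta\to0$, there is a radial solution $S=r^{-m}U$ in $\Omega$, homogeneous of degree $-m$, such that:*

*(i) $S$ is smooth in $\{t<r\}$ and locally $C^{1/2}$ in $\Omega$. With constants depending on $\delta$, we have $S\asymp|X|^{-m}$ and $|\partial_\eta S^\eta|+|\partial_\eta^2S^\eta|\le CS^\eta$. Moreover $S=\mathcal G(S^p)$ and $\dot S=\mathcal T\dot S$.*

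*(ii) Uniformly in $\delta$, we have $U\le C$ in $\Omega$, and $U\asymp\min(y/\delta,1)^m$ and $|DU|\le C$ in $\Gamma$. For each $\kappa>0$ there is $R$ such that $|U-L|+|DU|\le\kappa$ for $R\delta\le y<1$ and all small $\delta$.*

*Proof.* Let $g(U)=|U|^{p-1}U-L^{p-1}U$ and $\sigma=t/r$. Equation (1.1) becomes
$$(1-\sigma^2)U''-2m\sigma U'=g(U). \tag{2.1}$$
In $\Gamma$, where $y=-1/\sigma$, this is
$$(1-y^2)D^2U+(1-2m-y^2)DU+g(U)=0. \tag{2.2}$$

*Step 1: inside the cone.* For $\delta>0$, let $U$ be the solution of (2.2) such that $y^{-m}U$ is smooth and even, with value $\delta^{-m}$ at $0$. Then $P(\xi)=\xi^{-m}U(\delta\xi)$ solves
$$(1-\delta^2\xi^2)P''+\Big(\frac2\xi-2(m+1)\delta^2\xi\Big)P'-m(m+1)\delta^2P+|P|^{p-1}P=0,$$
with $P(0)=1$ and $P'(0)=0$. So $P$ depends continuously on $\delta\ge0$, locally in $C^1$. Let $G$ be the primitive of $g$ vanishing at $0$, and set
$$H=\tfrac12(1-y^2)(DU)^2+G(U).$$
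Then $H(0+)=0$ and $DH=-(1-2m)(DU)^2$, so $H<0$. Hence $U$ exists on $(0,1)$, is positive, and $U$ and $(1-y^2)(DU)^2$ are bounded uniformly in $\delta$.

For $\delta=0$, the function $q=\xi^mP$ solves $D^2q+(1-2m)Dq+g(q)=0$, with $D=\xi\partial_\xi$. The same Lyapunov argument gives $q>0$ and $(q,Dq)\to(L,0)$. The orbit spirals, because $(1-2m)^2<4g'(L)=8(1-m)$.

The minimum of $G$ on $(0,\infty)$ is $G(L)$. Thus, for large $R$ and small $\delta$, $H-G(L)$ is small at $y=R\delta$, and it stays small on $[R\delta,1)$. This proves the assertions of (ii) in $\Gamma$, except those on $DU$ for $y\ge\frac12$.

*Step 2: crossing the cone.* For $\sigma<-1$, the derivative of $(\sigma^2-1)^mU'$ is $-(\sigma^2-1)^{m-1}g(U)$, which is integrable at $-1$. So $(\sigma^2-1)^mU'$ has a limit $\mathcal C(\delta)$ at $-1$, locally uniformly in $\delta$.

Suppose that $\mathcal C\neq0$ on some interval $(0,\delta_1)$. The zeros of $DU$ are simple, and they stay away from $y=0$ and $y=1$, locally uniformly in $\delta$. Their number is therefore constant. But it tends to infinity as $\delta\to0$, since $q$ spirals. Hence $\mathcal C(\delta)=0$ along a sequence $\delta\to0$. For these values,
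$$U'(\sigma)=(1-\sigma)^{-m}\int_0^1\lambda^{m-1}(1-\sigma_\lambda)^{m-1}g(U(\sigma_\lambda))\,d\lambda,\qquad \sigma_\lambda=-1+\lambda(\sigma+1). \tag{2.3}$$
The integral is bounded by $C\sup|g(U)|$ for all $\sigma<1$. This completes the estimates on $DU$.

For $\sigma>-1$, we use (2.3) as a Volterra equation, whose solutions satisfy (2.1). By Gronwall's lemma it has a solution on $[-1,1)$, with $|U-L|\le C|U(-1)-L|$ and $|U'|\le C(1-\sigma)^{-m}$. Bootstrapping in (2.3) shows that $U$ is smooth across $\sigma=-1$.

*Step 3: the remaining assertions.* The generator $K=x_1\partial_t+t\partial_{x_1}$ satisfies
$$Kr=\sigma\vartheta r,\qquad K\vartheta=\sigma(1-\vartheta^2),\qquad K\sigma=\vartheta(1-\sigma^2).$$
By (2.1), $(1-\sigma^2)U'$ and $((1-\sigma^2)\partial_\sigma)^2U$ are bounded on $[-1,1)$. This gives the bounds on the $\eta$-derivatives.

Apply Kirchhoff's formula from time $-R$ at a fixed point with $t<r$. The free part is $O(R^{-m})$, so $S=\mathcal G(S^p)$. This extends to $t=r$ by continuity. Differentiating $S^\eta=\mathcal G((S^\eta)^p)$ gives $\dot S=\mathcal T\dot S$. ∎

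In $\Gamma$, write $t=-\rho\cosh d$, $r=\rho\sinh d$ and $S=\rho^{-m}\Phi(d)$. Then
$$(\sinh^2d\;\Phi')'=-\sinh^2d\,\big(m(2-m)\Phi+\Phi^p\big),$$
and $\Phi\asymp(\delta+d)^{-m}$ for $d\le1$. Therefore $\psi_1:=-\sinh d\;\Phi'$ is positive, and
$$\dot S=-\vartheta\rho^{-m}\frac{\psi_1(d)}{\sinh d},\qquad \psi_1(d)\asymp \frac{d^2}{(\delta+d)^{m+2}}\quad\text{for } d\le1, \tag{2.4}$$
uniformly in $\delta$.

### 2.2 The neutral modes

**PROPOSITION 2.2.** *Let $\delta$ be small. Suppose that $\phi\ne0$ is continuous in $\Omega$, homogeneous of degree $-z$ with $\operatorname{Re}z=m$, and that $\phi=\mathcal T\phi$. Then $z=m$ and $\phi$ is a multiple of $\dot S$.*

*Proof. Step 1: reduction to an ODE.* Each Legendre component $\phi_\ell(t,r)\mathsf P_\ell(\vartheta)$ of $\phi$ satisfies the same equation. The Funk–Hecke formula gives
$$\phi_\ell(t,r)=\frac1{2r}\int_0^\infty\!\!\int_{|r-r'|}^{r+r'}\mathsf P_\ell\Big(\frac{r^2+r'^2-\lambda^2}{2rr'}\Big)\,r'\,(V\phi_\ell)(t-\lambda,r')\,d\lambda\,dr' .$$
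Since $V\le Cr^{-2}$ uniformly in $\delta$, the finite number $\sup r^m|\phi_\ell|$ is at most itself multiplied by
$$C\int_0^\infty\!\!\int_{|1-r'|}^{1+r'}\Big|\mathsf P_\ell\Big(\frac{1+r'^2-\lambda^2}{2r'}\Big)\Big|\,r'^{-1-m}\,d\lambda\,dr' .$$
This factor tends to $0$ as $\ell\to\infty$, by dominated convergence. So only finitely many $\ell$, independent of $\delta$, can occur. We fix one of them.

Put $\mu=1-z$ and $\mu_0=1-m$. By Lemma 5.3, $\phi$ is smooth in $\{t<0\}$. In $\{|t|<r\}$, the function $r^z\phi_\ell$ solves an ODE in $\sigma$, with exponents $0$ and $\mu$ at the regular singular point $\sigma=-1$. As $0<\operatorname{Re}\mu<1$, a $C^1$ solution that vanishes at $-1$ is zero. Hence $\phi_\ell$ is determined by its values in $\Gamma$.

In $\Gamma$ we have $\phi_\ell=\rho^{-z}\psi(d)/\sinh d$, where
$$\psi''=(\mu^2+\mathcal W)\psi,\qquad \mathcal W=\frac{\ell(\ell+1)-pU^{p-1}}{\sinh^2d}. \tag{2.5}$$
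The solution $\psi$ is *regular*, meaning that $\psi=O(d^{\ell+1})$ at $0$. For $\operatorname{Re}\mu<1$ and $\mu\neq0$, define the solution $J_\mu=e^{\mu d}\varphi$ of (2.5) by
$$\varphi(d)=1+\int_d^\infty\frac{e^{2\mu(d'-d)}-1}{2\mu}\,\mathcal W(d')\varphi(d')\,dd'. \tag{2.6}$$
Then $\varphi=1+O(e^{-2d})$, and $e^{-2d}\asymp1-y$. The solution $J_{-\mu}$ would produce a term $(1-y)^\mu$ in $\phi_\ell$, so $\psi$ is a multiple of $J_\mu$.

Call $\mu$ a *mode* if $J_\mu$ is regular. The smooth solutions $\partial_tS$ and $\dot S$ of the linearized equation show that $-m$ is a mode for $\ell=0$, and that $\mu_0$ is a mode for $\ell=1$. We must prove that, for small $\delta$, there is no other mode on the line $\operatorname{Re}\mu=\mu_0$.

*Step 2: a bound near $d=0$.* Let $\operatorname{Re}\mu=\mu_0$, or let $\ell=0$ and $\mu=-m$. We claim that there are $c,C$, independent of $\mu$ and of small $\delta$, such that regular solutions satisfy
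$$|\psi(d)|\le C\Big(\frac{d_0}d\Big)^m\big(|\psi(d_0)|+d_0|\psi'(d_0)|\big)\qquad\text{for } d\le d_0:=\frac c{1+|\mu|}. \tag{2.7}$$

Suppose $\ell\ge1$, and let $\psi^0$ be the regular solution for $\mu_0$ that is positive near $0$. Since $\psi_1>0$ solves (2.5) with $\ell=1$ and $\mu=\mu_0$, Sturm comparison shows that $\psi^0/\psi_1$ is nondecreasing. By (2.4), $\psi^0(d')\le C(d/d')^m\psi^0(d)$ for $d'\le d\le1$. Write $\psi=\psi^0h$, normalized by $h(0)=1$. Then
$$h'=(\mu^2-\mu_0^2)(\psi^0)^{-2}\int_0^d(\psi^0)^2h,$$
so $|h'|\le C|\mu|^2d\sup_{(0,d)}|h|$, because $2m<1$. Hence $|h-1|\le\frac12$ on $(0,d_0]$ if $c$ is small, and (2.7) follows.

Suppose $\ell=0$, and put $\omega^2=pL^{p-1}-\frac14=2-(m+\frac12)^2>0$. Writing $\psi=d^{1/2}h(\log d)$, we get $h''+(\omega^2+e)h=0$. By Proposition 2.1(ii), $|e|$ is as small as we wish on $R\delta\le d\le d_0$, provided $R$ is large and $c,\delta$ are small. On that interval, therefore, $|\psi|+d|\psi'|$ is bounded by a constant times its value at $d_0$. On $(0,d_*]$, with $d_*=\min(R\delta,d_0)$, the coefficient in (2.5) is $O(d_*^{-2})$. Gronwall's lemma completes the proof of (2.7).

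*Step 3: the modes on the line are bounded.* Let $\mu$ be a mode with $\operatorname{Re}\mu=\mu_0$ and $|\mu|$ large. Put $d_1=R'/|\mu|$, with $R'$ a large constant. By (2.6), at $d=d_1$,
$$J_\mu=e^{\mu d}(1+O(1/R')),\qquad J_\mu'=\mu e^{\mu d}(1+O(1/R')).$$
So $|\operatorname{Im}(J_\mu'\bar J_\mu)(d_1)|\ge|\mu|/2$. On the other hand,
$$\operatorname{Im}(J_\mu'\bar J_\mu)(d_1)=\operatorname{Im}(\mu^2)\int_0^{d_1}|J_\mu|^2 .$$
Gronwall's lemma on $[d_0,d_1]$ and (2.7) bound the last integral by $C/|\mu|$. Since $|\operatorname{Im}\mu^2|\le2|\mu|$, we obtain $|\mu|\le C$.

*Step 4: the limit $\delta\to0$.* Suppose that there are forbidden modes $\mu_\delta$ along a sequence $\delta\to0$. We may assume $\mu_\delta\to\mu$. By (2.6) and Proposition 2.1(ii), the solutions $J$ converge locally in $(d,\mu)$, together with their first derivatives, to the solutions $J^*$ for the potential
$$\mathcal W^*=\frac{\nu^2-1/4}{\sinh^2d},\qquad \nu^2=(m+\tfrac12)^2+\ell(\ell+1)-2 .$$
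These are explicit:
$$J^*_\mu=e^{\mu d}(1-e^{-2d})^{\frac12+\nu}\,{}_2F_1\big(\tfrac12+\nu,\tfrac12+\nu-\mu;1-\mu;e^{-2d}\big).$$
If $2\nu\notin\mathbb Z$, Gauss's connection formula gives, as $d\to0$,
$$J^*_\mu=\sum_\pm A_\pm(\mu)\,d^{\frac12\pm\nu}(1+O(d^2)),\qquad A_\pm(\mu)=\frac{c_\pm\,\Gamma(1-\mu)}{\Gamma(\frac12\mp\nu-\mu)},$$
where $c_\pm\neq0$ depend only on $\nu$. The leading behaviour $J_\mu^*\sim A_-d^{\frac12-\nu}$ holds for every $\nu>0$.

If $\ell\ge2$, then $\nu>2$ and $A_-(\mu)\ne0$. This contradicts the bound $|J^*_\mu|\le Cd^{-m}$ inherited from (2.7).

For $\ell=0,1$, let $\mu'$ be the known mode, namely $-m$ or $\mu_0$. By (2.7), the Wronskian satisfies
$$\frac{(J_{\mu_\delta}'J_{\mu'}-J_{\mu_\delta}J'_{\mu'})(d)}{\mu_\delta-\mu'}=(\mu_\delta+\mu')\int_0^dJ_{\mu_\delta}J_{\mu'}=O(d^{1-2m}).$$
Letting $\delta\to0$ and then $d\to0$, we find
$$\frac{A_+(\mu)A_-(\mu')-A_-(\mu)A_+(\mu')}{\mu-\mu'}=0, \tag{2.8}$$
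where the quotient is read as a derivative if $\mu=\mu'$.

If $\ell=1$, then $\nu=m+\frac12$. Here $A_-(\mu_0)\neq0$, and $A_+$ is a nonvanishing multiple of $1/\Gamma(-m-\mu)$. Its only zero on the line is $\mu_0$, and this zero is simple. So (2.8) is impossible.

If $\ell=0$, then $\nu=i\omega$. With $a=m-\frac12$ and $\mu=\mu_0-i\kappa$, (2.8) reads
$$\frac{\Gamma(a+i\kappa+i\omega)}{\Gamma(a+i\kappa-i\omega)}=\frac{\Gamma(a+1+i\omega)}{\Gamma(a+1-i\omega)} .$$
The right-hand side has modulus one. By the product formula, $|\Gamma(a+ib)|$ is strictly decreasing in $|b|$, so $\kappa=0$. The identity then reduces to $a+i\omega=a-i\omega$, which is false. ∎

## 3. The linearized equation

We first describe the solvability condition for $1-\mathcal T$ and compute a sign, which will make solitons of the same sign separate. We then invert the operator.

### 3.1 The adjoint mode

Define
$$\Psi=\mathbf 1_\Gamma\,(t^2-r^2)^{m-1}\dot S,\qquad \langle h\rangle=\int V\Psi h\,dX .$$
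The function $V\Psi$ is homogeneous of degree $m-4$ and integrable on the unit sphere. So $\langle\cdot\rangle$ is bounded on $\mathcal B$ and invariant under $h\mapsto\lambda^mh(\lambda\,\cdot)$. For a bounded neighbourhood $\mathcal E$ of the origin, put
$$Z_{\mathcal E}=(\mathcal T-1)(\mathbf 1_{\mathcal E}\dot S)=[\mathcal G,\mathbf 1_{\mathcal E}](V\dot S).$$
This belongs to $\mathcal B$ by Lemma 5.1(iii).

**LEMMA 3.1.** *(i) If $\mathcal G|F|\in\mathcal B$, then $\langle\mathcal GF\rangle=\int\Psi F\,dX$. Consequently $\langle(1-\mathcal T)g\rangle=0$ for $g\in\mathcal B$, and $\gamma_0:=\langle Z_{\mathcal E}\rangle$ does not depend on $\mathcal E$.*

*(ii) If $\delta$ is small, then $\gamma_0>0$.*

*Proof.* (i) Let $\zeta=t^2-r^2$. In $\{t<0\}$, the homogeneity of $\dot S$ gives
$$\Box(\zeta_+^\alpha\dot S)=\zeta_+^\alpha V\dot S+4\alpha(\alpha+1-m)\zeta_+^{\alpha-1}\dot S$$
for large $\operatorname{Re}\alpha$. Analytic continuation to $\alpha=m-1\in(-1,0)$ shows that $\Box\Psi=V\Psi$ as distributions, away from the origin. The difference of the two sides is homogeneous of degree $m-4>-4$, so the equation also holds at the origin. Since $\Psi$ is supported in $\overline\Gamma$, it is the advanced solution with source $V\Psi$. Fubini's theorem gives (i).

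(ii) Let $\chi(t)$ be smooth, equal to $0$ for $t\le-2$ and to $1$ for $t\ge-1$. By (i), and since only $\Gamma$ matters, we may replace $\mathbf 1_{\mathcal E}$ by $\chi$. In $\Gamma$,
$$(\mathcal T-1)(\chi\dot S)=-\mathcal G(\chi''\dot S+2\chi'\partial_t\dot S),$$
and therefore
$$\gamma_0=-\int_\Gamma(t^2-r^2)^{m-1}\dot S\,(\chi''\dot S+2\chi'\partial_t\dot S)\,dX .$$
With $Y=mU-(1-y^2)DU$, we have
$$\dot S=t\vartheta r^{-m-1}Y,\qquad \partial_t\dot S=\vartheta r^{-m-1}(Y-DY).$$
By (2.2), $DY=(1-m+y^2)DU+g(U)$. By Proposition 2.1(ii), $Y$ and $DY$ are bounded and converge pointwise to $mL$ and $0$. Also $\int_0^{|t|}(t^2-r^2)^{m-1}r^{-2m}dr=C/|t|$, with $C$ finite because $2m<1$. By dominated convergence, $\gamma_0$ tends to a positive multiple of
$$-\int(|t|\chi''-2\chi')\,dt=1. \qquad ∎$$

From now on, $\delta$ is fixed so that Proposition 2.2 and Lemma 3.1 hold, and constants may depend on it. We set $\Pi(h)=-\langle h\rangle/\gamma_0$, so that $\Pi(Z_{\mathcal E})=-1$.

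### 3.2 Inversion modulo the boost

**PROPOSITION 3.2.** *For small $\varepsilon$, the operator $1-\mathcal T$ has bounded inverses $R_\pm$ on $\mathcal B_{m\pm\varepsilon}$. If $\mathcal E$ is a bounded neighbourhood of the origin, then*
$$\mathcal Rh:=\mathbf 1_{\mathcal E^c}R_+h+\mathbf 1_{\mathcal E}R_-h$$
*defines a bounded operator on $\mathcal B$, and*
$$(1-\mathcal T)\mathcal Rh=h+\Pi(h)Z_{\mathcal E}. \tag{3.1}$$

*Proof.* We use the Mellin transform and a shift of contour, as in elliptic theory on cones. Let $\Sigma=\Omega\cap\{|X|=1\}$ and $\varsigma=-\log|X|$.

*Step 1: the symbol.* For $0<\operatorname{Re}z<1$, identify $C(\Sigma)$ with the continuous functions homogeneous of degree $-z$. Let $\hat{\mathcal T}(z)$ be the action of $\mathcal T$ on this space. It is holomorphic in $z$ by Lemma 5.1(i), and $\hat{\mathcal T}(z)^3$ is compact by Lemma 5.2.

Compare the values of $\mathcal T^3g$ at $X$ and at $e^{\pi/|\operatorname{Im}z|}X$. Homogeneity and Lemma 5.2 then give $\|\hat{\mathcal T}(z)^3\|\le C|\operatorname{Im}z|^{-\theta}$ for large $|\operatorname{Im}z|$, locally uniformly in $\operatorname{Re}z$. By the analytic Fredholm theorem,
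$$(1-\hat{\mathcal T})^{-1}=(1+\hat{\mathcal T}+\hat{\mathcal T}^2)(1-\hat{\mathcal T}^3)^{-1}$$
is meromorphic, with finitely many poles in each closed substrip. At a pole, the leading Laurent coefficient maps into the kernel of $1-\hat{\mathcal T}(z)$. By Proposition 2.2, for small $\varepsilon$ the only pole in $|\operatorname{Re}z-m|\le2\varepsilon$ is $z=m$.

*Step 2: this pole is simple.* Otherwise, the two leading Laurent coefficients give a solution $\phi=\varsigma\dot S+g_1$ of $\phi=\mathcal T\phi$, with $g_1$ homogeneous of degree $-m$. Put $h_\lambda=(\mathcal T-1)(\mathbf 1_{|X|<\lambda}\phi)$, which lies in $\mathcal B$ by Lemma 5.1(iii). By Lemma 3.1(i), $\langle h_\lambda\rangle$ is independent of $\lambda$. But
$$\lambda^mh_\lambda(\lambda X)=h_1(X)-(\log\lambda)\,Z_{\{|X|<1\}}(X).$$
This forces $\gamma_0=0$, a contradiction. So the pole is simple, and its residue has range $\mathbb C\dot S$.

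*Step 3: the inverses.* Choose $l$ so large that $\|\hat{\mathcal T}(z)^l\|\le C(1+|z|)^{-2}$ in the strip. For $\beta=m\pm\varepsilon$, set
$$\mathcal K_\beta(\varsigma)=\frac1{2\pi i}\int_{\operatorname{Re}z=\beta}e^{z\varsigma}\,\hat{\mathcal T}(z)^l(1-\hat{\mathcal T}(z))^{-1}dz .$$
Moving the contour by $\pm\varepsilon/2$ gives $\|\mathcal K_\beta(\varsigma)\|\le Ce^{\beta\varsigma-\varepsilon|\varsigma|/2}$. Hence $\sum_{i<l}\mathcal T^i+\mathcal K_\beta*$, with convolution in $\varsigma$, is bounded on the continuous functions of $\mathcal B_\beta$.

This operator is a two-sided inverse of $1-\mathcal T$ there. For functions with compact support in $\varsigma$, this follows by taking Laplace transforms on $\operatorname{Re}z=\beta$. The general case follows by truncation and dominated convergence. Since $\mathcal T^3$ maps $\mathcal B_\beta$ to continuous functions, $1+\mathcal T+\mathcal T^2+(1-\mathcal T)^{-1}\mathcal T^3$ is the inverse on all of $\mathcal B_\beta$.

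By the residue theorem, $R_+h-R_-h=c(h)\dot S$ for $h\in\mathcal B$ and some number $c(h)$. Thus $\mathcal Rh=R_+h-c(h)\mathbf 1_{\mathcal E}\dot S$, and $(1-\mathcal T)\mathcal Rh=h+c(h)Z_{\mathcal E}$. The definition of $\mathcal R$ shows that it is bounded on $\mathcal B$. Applying $\langle\cdot\rangle$ gives $c(h)=\Pi(h)$. ∎

## 4. Proof of Theorem 1

We proceed in three subsections:

- In 4.1, we write the equation as a system indexed by solitons and shells.
- In 4.2, we solve this system for given rapidities, up to the solvability conditions.
- In 4.3, we choose the rapidities and conclude.

### 4.1 The ansatz

Let $b=S(-1,e_1)>0$ and
$$c_*=\frac{2^{m/2}b}{\gamma_0}\int_{1<|X|<e}V\Psi\,|X_-|^{-m}dX .$$
In $\Gamma$ we have $\sqrt2|X_\mp|=|t|\pm x_1\ge|t|(1\pm\vartheta)/2$. So $\Psi|X_\pm|^{-\beta}$ is integrable on the shell for every $\beta<1$.

By (2.4), $\Psi$ is odd in $x_1$ and positive in $\Gamma\cap\{x_1<0\}$, which is where $|X_-|^{-m}$ is larger. Hence $c_*>0$. Replacing $X_-$ by $X_+$ changes the sign of the integral.

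For $\eta\in\mathbb R^k$, define
$$\mathcal F_j(\eta)=c_*\big(e^{-m(\eta_j-\eta_{j-1})}-e^{-m(\eta_{j+1}-\eta_j)}\big),$$
omitting the first term if $j=1$ and the second if $j=k$. The Toda system $\bar\eta'=\mathcal F(\bar\eta)$ has the solution
$$\bar\eta_j(\tau)=\frac1m\Big(j-\frac{k+1}2\Big)\log\tau+b_j,\qquad c_*e^{-m(\bar\eta_{j+1}-\bar\eta_j)}=\frac{j(k-j)}{2m\tau},$$
where the constants $b_j$ are chosen to satisfy the second relation.

Let $M$ be large, and then $A$ large in terms of $M$. Constants $C$ depend on neither of them, while $C_M$ may depend on $M$. For $n\ge0$, put $\tau_n=A+n$ and $\bar\eta_{j,n}=\bar\eta_j(\tau_n)$. The set
$$\mathcal P=\big\{(\eta_{j,n}):\ |\eta_{j,n}-\bar\eta_{j,n}|\le1,\ \ |\eta_{j,n+1}-\eta_{j,n}|\le M/\tau_n\big\}$$
is nonempty, convex, and compact for the product topology.

**The shells.** These do not depend on $\eta\in\mathcal P$. Let
$$|X|_{j,n}=|\Lambda_{-\bar\eta_{j,n}}X|,\qquad \mathcal E_{j,n}=\{X\in\Omega:\ |X|_{j,n}<e^{-n}\}.$$
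Since $|\Lambda_\theta X|\le e^{|\theta|}|X|$, the sets $\mathcal E_{j,n}$ decrease in $n$ and have empty intersection. So for each $j$, the sets
$$\mathcal A_{j,0}=\Omega\setminus\mathcal E_{j,0},\qquad \mathcal A_{j,n}=\mathcal E_{j,n-1}\setminus\mathcal E_{j,n}\quad(n\ge1)$$
partition $\Omega$. On $\mathcal A_{j,n}$, we put
$$|X|_j=|X|_{j,n},\qquad S_j=S^{\eta_{j,n}},\qquad W_{j,n}=|X|_j^{-m}(e^n|X|_j)^{-\varepsilon}.$$
There $e^n|X|_j\ge1$, and also $e^n|X|_j\le3$ if $n\ge1$. We use the norms
$$\|g\|_{j,n}=\sup_\Omega\ |X|_{j,n}^m\,\exp\big(\varepsilon\,|n+\log|X|_{j,n}|\big)\,|g| .$$

By the *frame $(j,n)$*, we mean the coordinates obtained by the boost of rapidity $\eta_{j,n}$ and the dilation by $e^n$, with solutions rescaled by their natural homogeneity. In this frame:

- $S^{\eta_{j,n}}$ becomes $S$;
- $\|\cdot\|_{j,n}$ is uniformly equivalent to the norm of $\mathcal B$;
- $\mathcal E_{j,n}$ is the trace on $\Omega$ of an ellipsoid lying between two fixed balls.

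Let $\mathcal T_{j,n}$, $\mathcal R_{j,n}$, $\Pi_{j,n}$ and $Z_{j,n}$ be the objects of Section 3 in this frame, with $\mathcal E=\mathcal E_{j,n}$. They are uniformly bounded for $\|\cdot\|_{j,n}$. They are also norm-continuous in $\eta_{j,n}$, by Proposition 2.1(i), the resolvent identity and the formula $R_+-R_-=\Pi(\cdot)\dot S$.

**The system.** Let
$$\mathcal D=\{X\in\Omega:\ |X|<2T_0,\ t>-T_0\},\qquad T_0=A^{-C_0},$$
with $C_0$ so large that $\mathcal D\subset\mathcal E_{j,0}$ for all $j$. Then $\mathcal A_{j,n}\subset\mathcal D$ for $n\ge n_A:=C\log A$. We look for positive functions $u_1,\dots,u_k$ on $\Omega$ such that
$$u_j=\mathcal G(u_j^p+I_j),\qquad I_j=\mathbf 1_{\mathcal D}\,u_j^p\,\Theta,\qquad \Theta=\frac{(\sum_iu_i)^p}{\sum_iu_i^p}-1. \tag{4.1}$$
Their sum then solves (1.1) in $\mathcal D$.

We write $u_j=S_j+v_j$ and $v_j=\sum_{n\ge0}v_{j,n}$. Telescoping gives
$$\mathcal G(S_j^p)-S_j=\sum_{n\ge0}E_{j,n},\qquad E_{j,n}=[\mathcal G,\mathbf 1_{\mathcal E_{j,n}}]\big((S^{\eta_{j,n+1}})^p-(S^{\eta_{j,n}})^p\big).$$
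By Taylor's formula, Proposition 2.1(i) and Lemma 5.1(iii),
$$\big\|E_{j,n}-(\eta_{j,n+1}-\eta_{j,n})Z_{j,n}\big\|_{j,n}\le C_M\tau_n^{-2}. \tag{4.2}$$
Put
$$N_j=u_j^p-S_j^p-pS_j^{p-1}v_j,\qquad L_j=\sum_{n'}\big(pS_j^{p-1}-V^{\eta_{j,n'}}\big)v_{j,n'},$$
$$h_{j,n}=E_{j,n}+\mathcal G\big(\mathbf 1_{\mathcal A_{j,n}}(L_j+N_j+I_j)\big).$$
Suppose that $(1-\mathcal T_{j,n})v_{j,n}=h_{j,n}$ for all $j$ and $n$. Summing over $n$ then gives (4.1); the estimates below show that all the series converge absolutely. By (3.1), it is therefore enough to solve
$$v_{j,n}=\mathcal R_{j,n}h_{j,n}, \tag{4.3}$$
$$\Pi_{j,n}(h_{j,n})=0. \tag{4.4}$$

### 4.2 Solution for given rapidities

Let $\|v\|=\sup_{j,n}\tau_n\|v_{j,n}\|_{j,n}$ and $\eta_{\cdot,n}=(\eta_{j,n})_j$.

**PROPOSITION 4.1.** *For each $\eta\in\mathcal P$, equation (4.3) has a solution with $\|v\|\le CM$. The numbers $\varrho_{j,n}(\eta)$ defined by*
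$$\Pi_{j,n}(h_{j,n})=-(\eta_{j,n+1}-\eta_{j,n})+\mathcal F_j(\eta_{\cdot,n})+\varrho_{j,n}(\eta)$$
*are continuous on $\mathcal P$, and*
$$|\varrho_{j,n}|\le\frac C{\tau_n}\quad(n\ge0),\qquad |\varrho_{j,n}|\le C_M\frac{\log\tau_n}{\tau_n^2}\quad(n\ge n_A). \tag{4.5}$$

*Proof.* We work in a ball $\|v\|\le C_1M$, with $C_1$ fixed in Step 3.

*Step 1: the terms $L_j$ and $N_j$.* For all $n$ and $n'$, the ratios $|X|_{j,n'}/|X|_{j,n}$ and $\tau_{n'}/\tau_n$ lie between $e^{\pm C|n-n'|/A}$. Hence, on $\mathcal A_{j,n}$,
$$|v_{j,n'}|\le\frac{C\|v\|}{\tau_n}e^{-\varepsilon|n-n'|/2}\,W_{j,n},\qquad \big|V^{\eta_{j,n}}-V^{\eta_{j,n'}}\big|\le\frac{CM}{\tau_n}e^{\varepsilon|n-n'|/4}\,|X|_j^{-2}.$$
Summing over $n'$, we find that $|v_j|\le C\|v\|\tau_n^{-1}W_{j,n}$. In particular,
$$u_j=S^{\eta_{j,n}}\big(1+O(C_M/\tau_n)\big)\quad\text{on }\mathcal A_{j,n}. \tag{4.6}$$
We also get $|L_j|+|N_j|\le C_M\tau_n^{-2}|X|_j^{-2}W_{j,n}$ there. By Lemma 5.1(i) with $\beta=m\pm\varepsilon$,
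$$\big\|\mathcal G\big(\mathbf 1_{\mathcal A_{j,n}}(L_j+N_j)\big)\big\|_{j,n}\le C_M\tau_n^{-2}. \tag{4.7}$$
The same bound holds for the Lipschitz constant of this expression with respect to $\|v\|$.

*Step 2: the size of the interaction.* Let $X\in\mathcal D\cap\mathcal A_{j,n}\cap\mathcal A_{i,n'}$. Then $n,n'\ge1$ and
$$|n-n'|\le C+|\bar\eta_{j,n}|+|\bar\eta_{i,n'}|,$$
so $|n-n'|\le C\log\tau_n$. Put $\theta_i=\eta_{i,n}-\eta_{j,n}$. In the frame $(j,n)$, we have $|X|\asymp1$, and (4.6) gives
$$u_i=S^{\theta_i}\big(1+O(C_M\tau_n^{-1}\log\tau_n)\big),\qquad S^{\theta_i}\le C\tau_n^{-|i-j|}\,\Xi. \tag{4.8}$$
Here $\Xi=|X_+|^{-m}+|X_-|^{-m}$, and we used $|\Lambda_{-\theta}X|\ge\max(e^\theta|X_-|,e^{-\theta}|X_+|)$.

With $\zeta=\sum_{i\ne j}u_i/u_j$, elementary calculus gives
$$0\le\Theta\le C\zeta,\qquad \sum_i|u_i\partial_{u_i}\Theta|\le C\zeta,\qquad |\Theta-p\zeta|\le C\zeta^2 .$$
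Thus $|I_j|\le C\tau_n^{-1}\Xi$ in this frame. Since $1-m>m+\varepsilon$, Lemma 5.1(ii) yields
$$\big\|\mathcal G(\mathbf 1_{\mathcal A_{j,n}}I_j)\big\|_{j,n}\le C\tau_n^{-1}. \tag{4.9}$$
A change of $v$ by $\tilde v$ produces a relative change $O(\|\tilde v\|/\tau_n)$ in each $u_i$. So the Lipschitz constant in (4.9) is at most $C\tau_n^{-2}$.

*Step 3: the fixed point.* By (4.2), (4.7) and (4.9), the right-hand side of (4.3) has norm at most $CM+C_M/A$, and Lipschitz constant at most $C_M/A$. For $C_1$ and $A$ large, it is a contraction of the ball.

Each component of each Picard iterate is continuous in $\eta$ for the product topology, because the series over $n'$ converge uniformly. The iterates converge uniformly on $\mathcal P$, so $\varrho_{j,n}$ is continuous. Since $\Pi_{j,n}(Z_{j,n})=-1$ and $|\mathcal F_j|\le C/\tau_n$, the same three estimates give the first bound in (4.5).

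*Step 4: the leading term.* Let $n\ge n_A$, so that $\mathcal A_{j,n}\subset\mathcal D$, and work in the frame $(j,n)$. By Lemma 3.1,
$$\Pi_{j,n}\big(\mathcal G(\mathbf 1_{\mathcal A_{j,n}}I_j)\big)=-\frac1{\gamma_0}\int_{\mathcal A_{j,n}}\Psi I_j\,dX .$$
By Step 2, $I_j=V\sum_{|i-j|=1}S^{\theta_i}+O(C_M\tau_n^{-2}\log\tau_n\,\Xi^2)$.

In $\Gamma$, the smoothness of $S$ up to the cone gives $S=|t|^{-m}(b+O(\rho^2/t^2))$. The time coordinate of $\Lambda_{-\theta}X$ has absolute value $(e^\theta|X_-|+e^{-\theta}|X_+|)/\sqrt2$. Treating the cases $e^\theta|X_-|\ge1$ and $e^\theta|X_-|\le1$ separately, we obtain, for $\theta\ge0$ and $X\in\Gamma$ with $|X|\asymp1$,
$$S^\theta=2^{m/2}b\,(e^\theta|X_-|)^{-m}+O\big((e^\theta|X_-|)^{-2m}\big).$$
The same formula holds for $S^{-\theta}$, with $X_+$ in place of $X_-$. Since $2m<1$, the function $\Psi\,\Xi^2$ is integrable on the shell. So all the error terms contribute $O(C_M\tau_n^{-2}\log\tau_n)$.

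The functions $V\Psi|X_\pm|^{-m}$ are homogeneous of degree $-4$. Along each ray, the ratio between the outer and inner radii of $\mathcal A_{j,n}$ is $e^{1+O(1/\tau_n)}$. By the definition of $c_*$, the neighbour $j+1$ therefore contributes $-c_*e^{-m\theta_{j+1}}$, and the neighbour $j-1$ contributes $+c_*e^{m\theta_{j-1}}$, up to $O(\tau_n^{-2})$. The sum of these two terms is $\mathcal F_j(\eta_{\cdot,n})$. Together with (4.2) and (4.7), this proves the second bound in (4.5). ∎

### 4.3 Conclusion

*Step 1: choice of the rapidities.* Given $\eta\in\mathcal P$, define $\tilde\eta$ by $\tilde\eta_{j,0}=\bar\eta_{j,0}$ and
$$\tilde\eta_{j,n+1}=\tilde\eta_{j,n}+\mathcal F_j(\tilde\eta_{\cdot,n})+\varrho_{j,n}(\eta).$$
Let $\xi=\tilde\eta-\bar\eta$. As long as $\max_j|\xi_{j,n}|\le1$, the mean value theorem gives
$$\xi_{j,n+1}=\xi_{j,n}+\frac{\alpha_{j-1}(\xi_{j-1,n}-\xi_{j,n})+\alpha_j(\xi_{j+1,n}-\xi_{j,n})}{\tau_n}+\varrho_{j,n}+O(\tau_n^{-2}),$$
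where $0\le\alpha_j\le C$ and $\alpha_0=\alpha_k=0$. For large $A$, the first two terms form a convex combination of the numbers $\xi_{i,n}$. By induction and (4.5),
$$\max_j|\xi_{j,n}|\le\sum_{n'}\Big(\max_j|\varrho_{j,n'}|+C\tau_{n'}^{-2}\Big)\le C_M\frac{\log A}A<1 .$$
Moreover $|\tilde\eta_{j,n+1}-\tilde\eta_{j,n}|\le C/\tau_n\le M/\tau_n$. So $\eta\mapsto\tilde\eta$ is a continuous map of $\mathcal P$ into itself. By the Schauder–Tychonoff theorem it has a fixed point, and at this point (4.4) holds. We have thus solved (4.1). From now on $M$ and $A$ are fixed.

*Step 2: the Cauchy problem.* For $t\le-T_0$, we have $u_j=\mathcal G(u_j^p)$ and $u_j\asymp|X|^{-m}$. By Lemma 5.3, $u=\sum_ju_j$ has smooth Cauchy data at $t=-T_0$.

Let $t<r$ and $|X|<T_0/10$. The part of the backward cone of $X$ above $t=-T_0$ lies in $\mathcal D$, and its closure avoids the origin. In that region $u$ is bounded, bounded below by a positive constant, and satisfies Duhamel's formula for (1.1). By persistence of regularity, $u$ is smooth in $\{t<r,\ |X|<T_0/10\}$.

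Put $r_1=T_0/20$, and choose smooth radial cut-offs:

- $\chi_1=1$ for $r\le3r_1/4$, and $\chi_1=0$ for $r\ge r_1$;
- $\chi_2=0$ for $r\le r_1/4$, and $\chi_2=1$ for $r\ge r_1/2$.

The data $\chi_1\chi_2(u,\partial_tu)(-T)$ are bounded in $H^4\times H^3$ as $T\to0$. For small $T<r_1/32$, they therefore launch a $C^2$ solution $\tilde u$ on $[-T,T]\times\mathbb R^3$. By finite speed of propagation, $\tilde u=u$ near $r=5r_1/8$.

Take $u$ inside this radius and $\tilde u$ outside. This gives a $C^2$ solution in $\{-T\le t<\min(T,r)\}$, whose data $\chi_1(u,\partial_tu)(-T)$ are in $C_c^\infty$. After translating time by $T$, it is the solution of the theorem. Item (i) will follow from (iii). We keep the untranslated time in the rest of the proof.

*Step 3: the asymptotics.* A point $X=e^{-s}(-1,y)$ with $|y|\le2$ lies in $\mathcal A_{j,n}$ for some $n=s+O(\log s)$. Set $\eta_j(s)=\eta_{j,\lfloor s\rfloor}$. Then $|\eta_{j,n}-\eta_j(s)|\le Cs^{-1}\log s$, and (4.6) gives (ii).

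Let $\gamma=\cosh\eta_k(s)$, so that $\gamma^m\asymp s^{(k-1)/2}$. For $|y|\le2$, we have $S^{\eta_j}(-1,y)\le Ce^{m|\eta_j|}$, which is at most $C\gamma^m$. For $r\ge2|t|$, we have $|X|_j^2\ge r^2-t^2\ge3t^2$. This proves the upper bound on $\|u\|_{L^\infty}$.

For the lower bounds, consider the points
$$y_1=-\tanh\eta_k+\lambda\gamma^{-2},\qquad 0\le\lambda\le R,\qquad |(y_2,y_3)|\le\frac1{2\gamma},$$
where $R$ is a large constant. Their images under the boost are
$$\Lambda_{-\eta_k}(-1,y)=\gamma^{-1}\big(-1-\lambda\tanh\eta_k,\ \lambda,\ \gamma y_2,\ \gamma y_3\big).$$
For large $s$ these lie in $\Gamma$, so $y\in B$, and $S^{\eta_k}(-1,y)\asymp\gamma^m(1+\lambda)^{-m}$.

The other solitons are $o(\gamma^m)$ at these points. For $1<j<k$, this follows from the bound $Ce^{m|\eta_j|}$. For $j=1$, it follows from $|X_+|\asymp1$.

Hence $w\ge c\gamma^m$ at $\lambda=0$, which is the lower bound on $\|u\|_{L^\infty}$. If $R$ is large enough, then $w\le c\gamma^m/2$ at $\lambda=R$. So $w$ drops by at least $c\gamma^m/2$ along segments of length $R\gamma^{-2}$, whose cross-section has area $\pi/(4\gamma^2)$. By the Cauchy–Schwarz inequality,
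$$\int_B|\partial_{y_1}w|^2dy\ \ge\ c'\,\gamma^{2m}\cdot\gamma^{2}\cdot\gamma^{-2}\ \asymp\ s^{k-1}.$$
This proves (iii) and completes the proof of Theorem 1. ∎

## 5. Some elementary estimates

**LEMMA 5.1.** *(i) For $0<\beta<1$, we have $\mathcal G(|X|^{-\beta-2})\le C|X|^{-\beta}$.*

*(ii) We have $\mathcal G(\mathbf 1_{|X|\le1}|X_\pm|^{-m})\le C(1+|X|)^{m-1}$.*

*(iii) Suppose that $|F|\le|X|^{-m-2}(1+|\log|X||)$, and that $\mathcal E$ lies between two fixed balls centred at the origin. Then $[\mathcal G,\mathbf 1_{\mathcal E}]F$ is bounded in $\mathcal B$.*

*Proof.* Write $\mathcal GF(X)=\int F\,d\mathsf m_X$. The formula for $\mathcal G$ shows that the unit ball of $\mathbb R^4$ has mass at most $C/(1+|X|)$. By scaling, the ball of radius $\lambda$ has mass at most $C\lambda^2\min(1,\lambda/|X|)$. A dyadic sum gives (i).

The fundamental solution is $\frac1{2\pi}\mathbf 1_{t>0}\,\delta_0(2X_+X_--x_2^2-x_3^2)$, where $\delta_0$ is the Dirac mass. Integrating out $(x_2,x_3)$, we see that the projection of $\mathsf m_X$ on the $(X'_+,X'_-)$-plane is half the Lebesgue measure on a quadrant. So the set $\{|X'|\le1,\ |X'_\pm|\le\lambda\}$ has mass at most $C\min(\lambda,(1+|X|)^{-1})$. Multiplying by $\lambda^{-m}$ and summing over dyadic $\lambda\le1$ gives (ii).

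For (iii), write
$$[\mathcal G,\mathbf 1_{\mathcal E}]F=\mathbf 1_{\mathcal E^c}\mathcal G(\mathbf 1_{\mathcal E}F)-\mathbf 1_{\mathcal E}\mathcal G(\mathbf 1_{\mathcal E^c}F),$$
and apply (i) with $\beta=m+\varepsilon$ to the first term and with $\beta=m-\varepsilon$ to the second. ∎

**LEMMA 5.2.** *For $0<\beta<1$, the operator $\mathcal T$ preserves the continuous functions of $\mathcal B_\beta$. Moreover, $\mathcal T^3$ is bounded from $\mathcal B_\beta$ to $C^\theta(\Omega\cap\{\frac12\le|X|\le2\})$ for some $\theta>0$, locally uniformly in $\beta$.*

*Proof.* Extend $V$ to a homogeneous, locally $C^{1/2}$ function on $\mathbb R^4\setminus\{0\}$, and extend $g\in\mathcal B_\beta$ by zero. By causality, this changes nothing in $\Omega$. Assume that $g$ has norm one.

Let $V_\lambda$ be a smooth truncation of $V$, equal to $V$ for $\lambda^{-1}\le|X|\le\lambda$, and let $\mathcal T_\lambda=\mathcal GV_\lambda$. For a small $\kappa>0$,
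$$|V-V_\lambda|\le C\lambda^{-\kappa}(|X|^\kappa+|X|^{-\kappa})|X|^{-2}.$$
By Lemma 5.1(i), $|\mathcal T^ig-\mathcal T_\lambda^ig|\le C\lambda^{-\kappa}$ for $|X|\asymp1$ and $i\le3$. The case $i=1$ gives the first assertion.

By the energy inequality, $\mathcal T_\lambda g$ is bounded by $C\lambda^C$ in $L^\infty\cap H^1$ on the support of $V_\lambda$. Let $\delta_H$ denote the difference operator for a translation $H$, with $|H|\le1$. Then $F=V_\lambda\mathcal T_\lambda g$ satisfies $\|\delta_HF\|_{L^1}\le C\lambda^C|H|^{1/2}$. We have $\mathcal T_\lambda^3g=\mathcal G(V_\lambda\mathcal GF)$, so
$$\delta_H\mathcal T_\lambda^3g=\mathcal G\big((\delta_HV_\lambda)\,\mathcal GF(\cdot+H)\big)+\mathcal G\big(V_\lambda\,\mathcal G\delta_HF\big).$$
The kernel of $\mathcal G^2$ is $\frac1{8\pi}\mathbf 1_{t>r}$, which is bounded. Hence both terms are at most $C\lambda^C|H|^{1/2}$. Choosing $\lambda$ to be a small negative power of $|H|$ completes the proof. ∎

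**LEMMA 5.3.** *Let $t_0<0$, and let $u=\mathcal GF$ in $\{t\le t_0\}$. Assume either that $F=Vu$ and $|u|\le C|X|^{-m}$, or that $F=u^p$ and $u\asymp|X|^{-m}$. Then $u$ is $C^\infty$ in $\{t\le t_0\}$.*

*Proof.* We show by induction on $l$ that $\|u(t)\|_{H^l(B(x,1))}\le C_l|X|^{-m}$ for $t\le t_0$. This is true for $l=0$. If it holds for $l$, then Leibniz's rule or Moser's inequality gives $\|F(t)\|_{H^l(B(x,1))}\le C|X|^{-m-2}$.

Consider the contribution of $F(t-\lambda)$ to the norm of $(u,\partial_tu)(t)$ in $H^{l+1}\times H^l(B(x,1))$. By the strong Huygens principle, the energy inequality and $\dot H^1\subset L^6$, it is bounded by the $H^l$ norm of $F(t-\lambda)$ on the shell $\big||x'-x|-\lambda\big|\le2$. This shell is covered by $C(1+\lambda)^2$ unit balls, on which $|X'|\ge c(|X|+\lambda)$. The total is therefore at most
$$C\int_0^\infty(1+\lambda)(|X|+\lambda)^{-m-2}d\lambda\le C|X|^{-m}.$$
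This closes the induction. The higher time derivatives are given by the equation. ∎
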